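\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\bf\Large Kato Square Roots of Degenerate Elliptic Operators
with Smooth Real Coefficients
\footnotetext{2020 {\it Mathematics Subject Classification}. Primary 47B44; Secondary 35J70, 42B37, 47A60.
\endgraf {\it Key words and phrases}. Kato square root, degenerate elliptic operator, Riesz transform, sectorial form, circle diffeomorphism.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13.8cm}
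{\small {\bf Abstract}\quad
Let $A$ be a real sectorial matrix function on $\R^n$, smooth and bounded with all its derivatives, and let $L:=I-\dv(A\nabla)$. No condition is placed on the way in which $A$ degenerates. This article shows that Kato's square root property holds for all such operators if and only if $n\le2$. In the plane, the domain of $L^{1/2}$ is always the form domain, and the Riesz transform is bounded on $L^p$ for $p\in(1,2]$. For $n\ge3$ there is such an operator, of arbitrarily small angle and elliptic except at one point, for which both square root inequalities fail in every $L^p$, $p\in(1,\infty)$. This one operator has every sectorial matrix of the same angle as a high energy limit.}
\end{minipage}
\end{center}

\section{Introduction}\label{s1}

Kato \cite{Ka61,Ka62} asked whether the square root of the operator defined by a closed sectorial form has the same domain as the form. Lions \cite{Li62} proved this for elliptic operators with smooth coefficients, and McIntosh \cite{Mc72} disproved it for abstract forms. For uniformly elliptic operators with measurable coefficients, the answer is positive by Coifman, McIntosh and Meyer \cite{CMM82} on the line and by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{AHLMT02} on $\R^n$.

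Once smoothness had been removed, it was natural to ask how much ellipticity can be removed. Cruz-Uribe and Rios \cite{CR15} treated the operators $L_w:=-w^{-1}\dv(A\nabla)$, where $A$ degenerates like a scalar weight $w\in A_2(\R^n)$; see also \cite{ARR15}. Yang and Zhang \cite{YZ17} obtained
$$\|L_w^{1/2}f\|_{L^p(w)}\sim\|\nabla f\|_{L^p(w)},\qquad p\in\Big(\frac{2n}{n+1},2\Big],\quad w\in A_p(\R^n),$$
and a wider weighted theory was developed in \cite{CMR18}. Less is known when the degeneracy depends on the direction. Subelliptic operators arising from Lie groups were treated by ter Elst and Robinson \cite{ER97} and by Bandara, ter Elst and McIntosh \cite{BEM13}. Brocchi and Ros\'en \cite{BR24} posed the problem for general matrix weights and solved it under geometric conditions on an associated Riemannian metric.

Each of these results assumes that the degeneracy has some structure. Here we ask whether structure is needed when the coefficients are smooth and real, that is, whether Lions' theorem survives without ellipticity. The answer depends on the dimension.

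To be precise, let $\theta\in(0,\pi/2)$. A square matrix $T$ is said to have \emph{angle $\theta$} if
\begin{equation}\label{sector}
|\Im\langle T\xi,\xi\rangle|\le(\tan\theta)\,\Re\langle T\xi,\xi\rangle\quad\text{for all complex vectors }\xi.
\end{equation}
We call $A:\R^n\to\R^{n\times n}$ \emph{admissible of angle $\theta$} if $A$ is smooth and bounded with all its derivatives and every $A(x)$ has angle $\theta$. Then $S:=(A+A^{\rm T})/2$ is nonnegative and, with $\Lambda:=1+\tan\theta$,
\begin{equation}\label{bound}
|\langle A\xi,\eta\rangle|\le\Lambda|S^{1/2}\xi|\,|S^{1/2}\eta|.
\end{equation}
Write $\nabla_Sf:=S^{1/2}\nabla f$. The form
$$\mathfrak a(f,g):=\int_{\R^n}\big[A\nabla f\cdot\overline{\nabla g}+f\overline g\,\big]\,dx,\qquad f,g\in C_c^\infty(\R^n),$$
is closable, because it is the form of a sectorial operator (see \cite[Chapter VI]{Ka95}). The domain $V$ of its closure has the norm $\|f\|_V:=(\|f\|_2^2+\|\nabla_Sf\|_2^2)^{1/2}$. Let
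$$L:=I-\dv(A\nabla)$$
be the associated operator on $L^2(\R^n)$. Its adjoint corresponds to $A^{\rm T}$, and the term $I$ does not affect the domain of the square root. For $p\in(1,\infty)$ we consider the Riesz inequality and its reverse,
\begin{align}
\|f\|_p+\|\nabla_Sf\|_p&\le C\|L^{1/2}f\|_p,&&f\in D(L),\tag{R$_p$}\\
\|L^{1/2}f\|_p&\le C\big(\|f\|_p+\|\nabla_Sf\|_p\big),&&f\in C_c^\infty(\R^n).\tag{RR$_p$}
\end{align}
If $n=1$, then $L$ is self-adjoint and $D(L^{1/2})=V$. The next two theorems, proved in Section \ref{s7}, are our main results.

\begin{thm}\label{thm plane}
Let $n=2$ and let $A$ be admissible of any angle $\theta\in(0,\pi/2)$. Then
$$D(L^{1/2})=D((L^*)^{1/2})=V\quad\text{and}\quad\|L^{1/2}f\|_2\sim\|f\|_V.$$
Moreover, {\rm(R$_p$)} holds for $p\in(1,2]$ and {\rm(RR$_p$)} holds for $p\in[2,\infty)$. The constants depend only on $\theta$, $p$ and bounds for $A$ and finitely many of its derivatives.
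\end{thm}

\begin{thm}\label{thm space}
Let $n\ge3$ and $\theta\in(0,\pi/2)$. There is an admissible $A$ of angle $\theta$, with $A(x)=I$ for $|x|\ge1$ and $S(x)$ positive definite for $x\ne0$, such that

{\rm(i)} both {\rm(R$_p$)} and {\rm(RR$_p$)} fail for every $p\in(1,\infty)$;

{\rm(ii)} neither of the spaces $D(L^{1/2})$ and $V$ contains the other, and $D(L^{1/2})\ne D((L^*)^{1/2})$.
\end{thm}

Theorem \ref{thm plane} requires no doubling, Poincar\'e or H\"ormander condition, and $\det S$ may vanish to infinite order on any closed set. Nor does it assume the second order estimate on which the abstract theorem of \cite{ER97} rests.

Theorem \ref{thm space} shows that a single point of degeneracy can destroy Lions' theorem. In particular, the problem of \cite{BR24} has a negative answer for some smooth matrix weights. The theorem also limits the recent result of Chen, Jiang, Li and Li \cite{CJLL26}, which gives (R$_p$) for $p\in(1,2]$ whenever $A$ is symmetric: an arbitrarily small angle cannot replace symmetry there.

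\begin{rem}
The results for $A_2$ weights allow complex measurable coefficients and are not contained in Theorem \ref{thm plane}. We do not treat complex or measurable coefficients in the plane, and we do not know whether a counterexample with real analytic coefficients exists.
\end{rem}

The two theorems follow from three propositions. The first concerns a planar model. Let $q$ and $s$ be real smooth functions of $(x,y)\in\R^2$ with compact support, such that $q\ge0$ and $|s|\le\Lambda\sqrt q$. Put
\begin{equation}\label{model}
P:=\partial_x^2+s\,\partial_x\partial_y+q\,\partial_y^2,\qquad
\|v\|_*^2:=\|v\|_2^2+\|\partial_xv\|_2^2+\|\sqrt q\,\partial_yv\|_2^2.
\end{equation}

\begin{prop}\label{pro dec}
For any $u\in C_c^\infty(\R^2)$ there are $u_j\in H^2(\R^2)$ and $c_j\ge0$, $j\ge0$, such that $u=\sum_ju_j$ in $L^2$,
$$\sum_jc_j^2\le C\|u\|_*^2,\qquad 2^j\|u_j\|_2+\|u_j\|_*\le c_j,$$
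and, for all $t\in(0,2^{-j}]$ and $v\in C_c^\infty(\R^2)$,
\begin{equation}\label{gain}
t|\langle Pu_j,v\rangle|\le c_j(2^jt)^{1/2}\big(\|v\|_2+t\|v\|_*\big).
\end{equation}
The constant $C$ depends only on $\Lambda$ and the $C^3$ norms of $q$ and $s$.
\end{prop}

Proposition \ref{pro dec} is proved in Section \ref{s4}. It comes from an estimate for Schr\"odinger operators on the line whose constant is independent of the potential. For square roots of individual Sturm--Liouville operators with singular lower order terms, see \cite{GHN13}. The reduction of $L$ to $P$ uses the localization of Fefferman and Phong \cite{FP78}.

The second proposition says that two smooth vector fields in three variables can imitate any two skew-Hermitian matrices, even if one field is $\partial_1$ and the other is as small as we please. For a cube $Q$, write $\|F\|_{k,Q}:=(|Q|^{-1}\int_Q|F|^k)^{1/k}$.

\begin{prop}\label{pro real}
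Let $n\ge3$, let $Q\subset\R^n$ be an open cube of side at most $1$, and let $M_1,M_2$ be skew-Hermitian $N\times N$ matrices. Let $k\ge2$ be an integer and $\varepsilon>0$. For every sufficiently large $R$ there are a vector field $Y\in C_c^\infty(Q;\R^n)$ and a function $\Psi\in C_c^\infty(Q;\C^{N\times N})$ with $\|Y\|_{C^k}\le\varepsilon$, $|\Psi|\le1$ and
$$\|\Psi^*\Psi-I\|_{k,Q}+\|R^{-1}\partial_1\Psi-\Psi M_1\|_{k,Q}+\|R^{-1}Y\Psi-\Psi M_2\|_{k,Q}\le\varepsilon.$$
\end{prop}

Proposition \ref{pro real} is proved in Section \ref{s5}. Its main step encodes arbitrary unitary matrices in circle diffeomorphisms close to the identity. The use of rational translations with rapidly growing denominators is borrowed from Anosov and Katok \cite{AK70}.

In the third proposition, $L$ acts on vector-valued functions componentwise.

\begin{prop}\label{pro univ}
Let $n\ge3$ and $\theta\in(0,\pi/2)$. There is an admissible $A$ of angle $\theta$, with $A(x)=I$ for $|x|\ge1$ and $S(x)$ positive definite for $x\neq0$, which has the following property. For every $N$ and every complex $N\times N$ matrix $T$ of angle $\theta$, there are numbers $R_k\to\infty$, cubes $Q_k$ and linear maps $J_k:\C^N\to C_c^\infty(Q_k;\C^{3N})$ such that, for all $\xi,\eta\in\C^N$, $p\in(1,\infty)$ and $t>0$,

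{\rm(i)} $|J_k\xi|\le|Q_k|^{-1/2}|\xi|$ and $\langle J_k\xi,J_k\eta\rangle\to\langle\xi,\eta\rangle$;

{\rm(ii)} $\limsup_k|Q_k|^{\frac12-\frac1p}R_k^{-1}\|\nabla_SJ_k\xi\|_p\le(\Re\langle T\xi,\xi\rangle)^{1/2}$;

{\rm(iii)} $\|(I+t^2R_k^{-2}L)^{-1}J_k\xi-J_k(I+t^2T)^{-1}\xi\|_2\to0$, and the same holds for $L^*$ and $T^*$.
\end{prop}

Proposition \ref{pro univ} is proved in Section \ref{s6}. It lets us transplant McIntosh's abstract example into $L$.

The article is arranged as follows. Section \ref{s2} collects known facts, Section \ref{s3} contains the one-dimensional estimate, Sections \ref{s4} through \ref{s6} prove the propositions, and Section \ref{s7} deduces the theorems.

Finally, we fix some notation. We write $f\lesssim g$ if $f\le Cg$ with $C$ independent of the main parameters, and $f\sim g$ if also $g\lesssim f$. The norm of $L^p$ is $\|\cdot\|_p$, and $\|\cdot\|:=\|\cdot\|_2$. For a matrix, $|\cdot|$ is the operator norm. Cubes have sides parallel to the axes, $\T:=\R/\mathbb Z$, and $U(N)$ is the unitary group. A vector field $Y$ acts by $Yf:=Y\cdot\nabla f$.

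\section{Preliminaries}\label{s2}

This section recalls facts on square roots, commutators, sectorial matrices and obstacle problems.

\subsection{Square roots}

Let $t>0$ and $v:=(I+t^2L)^{-1}g$. Testing the equation for $v$ with $v$, and with $v-g$ when $g\in V$, gives
\begin{equation}\label{res}
\|v\|^2+t^2\|v\|_V^2\le\|g\|^2,\qquad\|v\|_V\le\Lambda\|g\|_V.
\end{equation}
Thus $\Theta_t:=tL(I+t^2L)^{-1}=t^{-1}[I-(I+t^2L)^{-1}]$ has norm at most $2/t$. We have
\begin{equation}\label{formula}
L^{1/2}f=\frac2\pi\int_0^\infty L(I+t^2L)^{-1}f\,dt,\qquad f\in D(L),
\end{equation}
and the same formula holds for matrices of angle $\theta$; see \cite[Chapter V]{Ka95}. The quadratic estimates for maximal accretive operators \cite{Mc86} give
\begin{equation}\label{quad}
\|L^{1/2}f\|^2\sim\int_0^\infty\|\Theta_tf\|^2\,\frac{dt}t,
\end{equation}
and $f\in L^2$ belongs to $D(L^{1/2})$ exactly when this integral is finite. The following duality argument goes back to \cite{Ka62,Li62}.

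\begin{lem}\label{lem dual}
{\rm(i)} If $L$ satisfies {\rm(R$_p$)}, then $L^*$ satisfies {\rm(RR$_{p'}$)}, where $1/p+1/p'=1$.

{\rm(ii)} If $L$ and $L^*$ satisfy {\rm(RR$_2$)}, then $D(L^{1/2})=D((L^*)^{1/2})=V$ with equivalent norms.
\end{lem}

\begin{proof}
Let $u,g\in C_c^\infty$. Then $f:=L^{-1/2}g\in D(L)$ and $\langle g,(L^*)^{1/2}u\rangle=\mathfrak a(f,u)$. So (i) follows from \eqref{bound} and H\"older's inequality. In (ii), both estimates extend to $V$ by density. For $f\in D(L)\cap D((L^*)^{1/2})$,
\begin{equation}\label{coer}
\|f\|_V^2=\Re\langle Lf,f\rangle\le\|L^{1/2}f\|\,\|(L^*)^{1/2}f\|.
\end{equation}
Hence $\|f\|_V\lesssim\|L^{1/2}f\|$ on $D(L)$, which is a core of $L^{1/2}$. The same applies to $L^*$.
\end{proof}

\subsection{Lipschitz functions and commutators}

Part (i) below is Glaeser's inequality \cite{Gl63}. Part (ii) is the Calder\'on commutator estimate in the form of Coifman and Meyer \cite{CM78}, applied to the first order operator $m(D)\frac{d}{dy}$.

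\begin{lem}\label{lem comm}
{\rm(i)} If $q\in C^2(\R^n)$ is nonnegative, then $|\nabla q|^2\le2\|\nabla^2q\|_\infty\,q$. In particular, $\sqrt q$ is Lipschitz when $\nabla^2q$ is bounded.

{\rm(ii)} Let $\rho$ be Lipschitz on $\R$ and let $|m^{(i)}(\eta)|\le C_i(1+|\eta|)^{-i}$ for all $i\ge0$. Then $\|[\rho,m(D)]f'\|\le C\|\rho'\|_\infty\|f\|$, where $C$ depends only on the constants $C_i$.
\end{lem}

\subsection{Sectorial matrices}

The next lemma is McIntosh's example \cite{Mc72}. We give the argument, since we need it for every angle.

\begin{lem}\label{lem mc}
For any $\theta\in(0,\pi/2)$ and $C>0$ there are a matrix $T$ of angle $\theta$ and a vector $\xi$ such that $|T^{1/2}\xi|^2>C\,\Re\langle T\xi,\xi\rangle$.
\end{lem}

\begin{proof}
Let $D:=\operatorname{diag}(2,4,\dots,2^N)$, and let $\Gamma_{jl}:=i/[\pi(j-l)]$ for $j\ne l$ and $\Gamma_{jj}:=0$. Then $\Gamma$ is Hermitian, and $|\Gamma|\le1$ by Hilbert's inequality. The matrix $T_z:=D(I+z\Gamma)D$ has angle $\theta$ for $|z|\le\sin\theta$, and $F(z):=T_z^{1/2}D^{-1}$ is holomorphic for $|z|<1$. If the lemma were false, then $|F(z)|^2\le2C$ for $|z|\le\sin\theta$, so $|F'(0)|$ would be bounded independently of $N$.

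However, $G:=F'(0)D$ solves $DG+GD=D\Gamma D$, whence $F'(0)_{jl}=2^j(2^j+2^l)^{-1}\Gamma_{jl}$. Therefore
$$N|F'(0)|\ge\Big|\sum_{j,l}F'(0)_{jl}\Big|=\sum_{j>l}\frac{2^j-2^l}{2^j+2^l}\,\frac1{\pi(j-l)}\gtrsim N\log N,$$
a contradiction.
\end{proof}

\subsection{An obstacle decomposition}\label{s2.4}

The chain rule $\nabla_SF(u)=F'(u)\nabla_Su$ extends by density to real $u\in V$, for smooth $F$ with $F(0)=0$ and $F'$ bounded. Take $F(u)=\varepsilon\tanh(u/\varepsilon)$ and let $\varepsilon\to0$. Since $\nabla_S$ is closed on $V$, we obtain
\begin{equation}\label{local}
\nabla_Su=0\quad\text{almost everywhere on }\{u=0\}.
\end{equation}
The chain rule also shows that $\mathfrak a-\langle\cdot,\cdot\rangle$ is a nonsymmetric Dirichlet form (see \cite[Section I.4]{MR92}). Hence $e^{-tL}$ is positive, has norm at most $e^{-t}$ on $L^p$ for $p\in[1,\infty]$, and is strongly continuous on $L^1$. By subordination the same is true of $e^{-tL^{1/2}}$. In particular, $L^{-1/2}$ is a contraction on every $L^p$.

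Let $-B$ generate a semigroup with these properties on real $L^1$, and let $\beta$ be a maximal monotone graph with $0\in\beta(0)$. By Brezis and Strauss \cite[Theorem 1]{BS73}, for every $f\in L^1$ there is $u\in D(B)$ such that $g:=f-Bu\in\beta(u)$ almost everywhere and $\|g\|_1\le\|f\|_1$. The choice $\beta=\alpha\operatorname{sgn}$ gives the following lemma.

\begin{lem}\label{lem obs}
For any real $f\in L^1\cap L^2$ and $\alpha>0$ there is a real $g$ with $|g|\le\alpha$ and $\|g\|_1\le\|f\|_1$, such that $|g|=\alpha$ almost everywhere on $\{L^{-1/2}(f-g)\ne0\}$.
\end{lem}

\section{A uniform estimate for Schr\"odinger operators on the line}\label{s3}

Let $W:\R\to[1,\infty)$ be bounded and continuous, and put
$$h:=-\frac{d^2}{dx^2}+W,\qquad\|v\|_h^2:=\|v'\|^2+\|W^{1/2}v\|^2.$$
The next lemma gains half a derivative on $v$, uniformly in $W$. The function $m$ in its proof is the reciprocal of the Green function on the diagonal, a local frequency used in \cite{DH87}.

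\begin{lem}\label{lem line}
There is an absolute constant $C$ such that, for all $w\in H^2(\R)$ and $v\in H^1(\R)$,
$$\int_\R\big(|w''|+W^{1/2}|w'|+W|w|\big)|v|\le\|hw\|\,\|v\|+C\big(\|hw\|\,\|w\|_h\,\|v\|\,\|v\|_h\big)^{1/2}.$$
\end{lem}

\begin{proof}
The interval $[1,\|W\|_\infty^{1/2}]$ is forward invariant for the equation $r'=W-r^2$. Letting the initial point tend to $-\infty$, and then reflecting the argument, we obtain functions $r_\pm$ on $\R$ with values in this interval such that
$$\pm r_\pm'+r_\pm^2=W.$$
Integration by parts gives $\|v'\mp r_\pm v\|=\|v\|_h$. Hence $m:=r_++r_-$ satisfies $\|mv\|\le2\|v\|_h$, and
\begin{equation}\label{l1}
\int m|v|^2\le2\|v\|\,\|v\|_h.
\end{equation}

Put $\omega_+:=r_-/m$ and $\omega_-:=-r_+/m=\omega_+-1$. Since $m'=m(r_--r_+)$, we have $\omega_\pm'=(r_+r_--W)/m$. Thus, for $z\in H^1(\R)$,
\begin{equation}\label{l2}
\int\frac Wm|z|^2=\int\frac{r_+r_-}m|z|^2+2\Re\int\omega_\pm z'\overline z.
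\end{equation}
As $r_+r_-\le m^2$ and $|\omega_\pm|\le1$, this and \eqref{l1} yield
\begin{equation}\label{l3}
\int\frac Wm|v|^2\le4\|v\|\,\|v\|_h.
\end{equation}
Next let $z_\pm:=w'\mp r_\pm w$. Then $\|z_\pm\|=\|w\|_h$ and $z_\pm'=-hw\mp r_\pm z_\pm$. Use \eqref{l2} with $z_\pm$ and $\omega_\pm$, and note that $\pm\omega_\pm r_\pm=r_+r_-/m$. We get
\begin{equation}\label{l4}
\int\frac Wm|z_\pm|^2=-\int\frac{r_+r_-}m|z_\pm|^2-2\Re\int\omega_\pm(hw)\overline{z_\pm}\le2\|hw\|\,\|w\|_h.
\end{equation}
Finally, $mw=z_--z_+$ and $mw'=r_-z_++r_+z_-$. Therefore
$$W^{1/2}|w'|+W|w|\le\Big(\frac Wm\Big)^{1/2}\big(|z_+|+|z_-|\big)\Big[m^{1/2}+\Big(\frac Wm\Big)^{1/2}\Big].$$
Multiply by $|v|$ and apply the Cauchy--Schwarz inequality with \eqref{l1}, \eqref{l3} and \eqref{l4}. Since $|w''|\le|hw|+W|w|$, the lemma follows.
\end{proof}

\section{Proof of Proposition \ref{pro dec}}\label{s4}

We decompose in the frequency dual to $y$ and apply Lemma \ref{lem line} on horizontal lines.

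Let $\lambda$ run over $1,2,4,\dots$. Choose standard real Littlewood--Paley multipliers $\Delta_\lambda=\varphi_\lambda(D_y)$ with $\sum_\lambda\Delta_\lambda^2=I$, where $\varphi_\lambda$ is supported in $\{\lambda/2\le|\eta|\le2\lambda\}$. Choose also $\widetilde\Delta_\lambda=\widetilde\varphi_\lambda(D_y)$, with $\widetilde\varphi_\lambda$ supported in $\{\lambda/8\le|\eta|\le4\lambda\}$ and equal to $1$ within distance $\lambda/4$ of $\supp\varphi_\lambda$. For $\lambda=1$ the lower bounds on $|\eta|$ are omitted. Put
$$W_\lambda:=1+\lambda^2q,\qquad\|v\|_{(\lambda)}^2:=\|\partial_xv\|^2+\|W_\lambda^{1/2}v\|^2,$$
and let $K_\lambda$ be convolution in $y$ with $\lambda(1+\lambda|y|)^{-3}$.

\begin{lem}\label{lem lp}
With constants independent of $\lambda$,

{\rm(i)} $\|K_\lambda|v|\|_{(\lambda)}\lesssim\|v\|_{(\lambda)}$;

{\rm(ii)} $\sum_\lambda\big(\|\Delta_\lambda v\|_{(\lambda)}^2+\|\widetilde\Delta_\lambda v\|_{(\lambda)}^2\big)\lesssim\|v\|_*^2$;

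{\rm(iii)} $\|\sum_\lambda\Delta_\lambda w_\lambda\|_*^2\lesssim\sum_\lambda\|w_\lambda\|_{(\lambda)}^2$.
\end{lem}

\begin{proof}
Since $\sqrt q$ is Lipschitz,
\begin{equation}\label{temp}
W_\lambda(x,y)\lesssim(1+\lambda|y-y'|)^2W_\lambda(x,y').
\end{equation}
So any convolution in $y$ dominated by $K_\lambda$ is bounded on $L^2(W_\lambda)$. This proves (i), as well as $\|\Delta_\lambda w\|_{(\lambda)}\lesssim\|w\|_{(\lambda)}$.

Let the $y$-spectrum of $v$ lie in $\supp\widetilde\varphi_\lambda$. Then $\lambda^{-1}\partial_yv$ is obtained from $v$ by such a convolution, and conversely if $\lambda\ge2$. Since $W_1$ is bounded, it follows for all $\lambda$ that $\|v\|_{(\lambda)}\sim\|v\|_*$ for these $v$.

By Lemma \ref{lem comm}(ii) with $\rho=\sqrt{q(x,\cdot)}$, the operators $\sum\pm\Delta_\lambda$ and $\sum\pm\widetilde\Delta_\lambda$, taken over any set of indices, are uniformly bounded for the Hilbert norm $\|\cdot\|_*$. Averaging over the signs gives (ii). For (iii), split the indices into five classes according to $\log_2\lambda$ modulo $5$. Within a class,
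$$\sum\Delta_\lambda w_\lambda=\Big(\sum\pm\widetilde\Delta_\lambda\Big)\Big(\sum\pm\Delta_\lambda w_\lambda\Big),$$
with the same signs in both factors, and we average again.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro dec}]
The operator $h_\lambda:=-\partial_x^2+W_\lambda$ is self-adjoint on $L^2(\R^2)$, with $h_\lambda\ge1$ and $\|h_\lambda^{1/2}w\|=\|w\|_{(\lambda)}$. Define
$$w_{\lambda,j}:=\mathbf 1_{[4^j,4^{j+1})}(h_\lambda)\Delta_\lambda u,\qquad u_j:=\sum_\lambda\Delta_\lambda w_{\lambda,j},\qquad b_j^2:=\sum_\lambda\|w_{\lambda,j}\|_{(\lambda)}^2.$$
The series for $u_j$ converges in $H^2$, because $\|\partial_x^2w_{\lambda,j}\|\lesssim(4^j+\lambda^2)\|\Delta_\lambda u\|$ and $\|\Delta_\lambda u\|$ decays rapidly. By the spectral theorem and Lemma \ref{lem lp},
$$u=\sum_ju_j,\qquad\sum_jb_j^2=\sum_\lambda\|\Delta_\lambda u\|_{(\lambda)}^2\lesssim\|u\|_*^2,\qquad2^j\|u_j\|+\|u_j\|_*\lesssim b_j.$$
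It remains to prove \eqref{gain} with $c_j$ a fixed multiple of $b_j$.

Fix $j$ and $t\le2^{-j}$, and write $w_\lambda:=w_{\lambda,j}$ and $v_\lambda:=\widetilde\Delta_\lambda v$. Then
$$\langle Pu_j,v\rangle=\sum_\lambda\langle(I-\widetilde\Delta_\lambda)P\Delta_\lambda w_\lambda,v\rangle+\sum_\lambda\langle P\Delta_\lambda w_\lambda,v_\lambda\rangle=:{\rm I}+{\rm II}.$$

Each of $q$ and $s$ is the sum of a function with $y$-spectrum in $[-\lambda/4,\lambda/4]$ and a function of size $O(\lambda^{-3})$. Only the latter parts contribute to I. Hence
$$\|(I-\widetilde\Delta_\lambda)P\Delta_\lambda w_\lambda\|\lesssim\lambda^{-2}\|\partial_xw_\lambda\|+\lambda^{-1}\|w_\lambda\|\lesssim\lambda^{-1}\|w_\lambda\|_{(\lambda)},$$
and $t|{\rm I}|\lesssim tb_j\|v\|\le b_j(2^jt)^{1/2}\|v\|$.

For II, we use $\lambda|s|\le\Lambda W_\lambda^{1/2}$, $\lambda^2q\le W_\lambda$, \eqref{temp} and the rapid decay of the kernel of $\Delta_\lambda$ and its derivatives. They give the pointwise bound
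$$|P\Delta_\lambda w_\lambda|\lesssim K_\lambda\big(|\partial_x^2w_\lambda|+W_\lambda^{1/2}|\partial_xw_\lambda|+W_\lambda|w_\lambda|\big).$$
Move $K_\lambda$ onto $|v_\lambda|$, apply Lemma \ref{lem line} for almost every $y$, and use H\"older's inequality in $y$. By Lemma \ref{lem lp}(i) and $\|h_\lambda w_\lambda\|\le2^{j+1}\|w_\lambda\|_{(\lambda)}$, we find
\begin{align*}
t|\langle P\Delta_\lambda w_\lambda,v_\lambda\rangle|
&\lesssim\|w_\lambda\|_{(\lambda)}\Big[2^jt\|v_\lambda\|+(2^jt)^{1/2}\big(\|v_\lambda\|\,t\|v_\lambda\|_{(\lambda)}\big)^{1/2}\Big]\\
&\lesssim(2^jt)^{1/2}\|w_\lambda\|_{(\lambda)}\big(\|v_\lambda\|+t\|v_\lambda\|_{(\lambda)}\big).
\end{align*}
Summing in $\lambda$ by the Cauchy--Schwarz inequality and Lemma \ref{lem lp}(ii) proves \eqref{gain}.
\end{proof}

\section{Proof of Proposition \ref{pro real}}\label{s5}

We first realize unitary matrices by maps of $\T$, then skew-Hermitian matrices by flows on $\T^2$, and finally add the variable $x_1$. A \emph{step function} on $\T$ is one that is constant on each arc of a finite partition.

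\begin{lem}\label{lem circle}
Let $U_1,\dots,U_\ell\in U(N)$, $k\in\mathbb N$ and $\varepsilon>0$. There are real functions $\gamma_j\in C^\infty(\T)$ with $\|\gamma_j\|_{C^k}\le\varepsilon$, and a step function $\sigma:\T\to U(N)$, such that for each $j$
$$|\sigma(y+\gamma_j(y))-\sigma(y)U_j|\le\varepsilon$$
outside a set of measure at most $\varepsilon$.
\end{lem}

\begin{proof}
Matrices of finite order are dense in $U(N)$. Fix an $\varepsilon$-net of $U(N)$ consisting of $K$ such matrices.

A \emph{configuration} consists of a step function $\sigma:\T\to U(N)$, real smooth functions $\gamma_j$, and sets $E_j$, where $E_j$ is a finite union of arcs on each of which $\gamma_j$ is a rational constant. Its defects and its bad mass are
$$d_j(y):=\sigma(y)U_j\,\sigma(y+\gamma_j(y))^{-1},\qquad b:=\sum_j\big|\{y\in E_j:|d_j(y)-I|>\varepsilon\}\big|.$$
We claim that, for any $\delta>0$, there is a new configuration with
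\begin{equation}\label{step}
E_j'\subset E_j,\quad|E_j\setminus E_j'|\le\delta,\quad\|\gamma_j'-\gamma_j\|_{C^k}\le\delta,\quad b'\le(1-1/K)b.
\end{equation}
In this proof, primes label the new objects.

Choose $G$ in the net so that the sets
$$F_j:=\{y\in E_j:\ |d_j(y)-I|>\varepsilon,\ |d_j(y)-G|\le\varepsilon\}$$
satisfy $\sum_j|F_j|\ge b/K$. Let $\nu$ be the order of $G$. Remove from $E_j$ small neighborhoods of finitely many points, of total measure at most $\delta$. We can arrange that the remaining set $E_j'$ is a finite union of disjoint closed arcs, near each of which $\gamma_j(y)$, $\sigma(y)$ and $\sigma(y+\gamma_j(y))$ are constant. Each of these arcs lies in $F_j$ or misses it, so there is a real $\chi_j\in C^\infty(\T)$ with $\chi_j=\mathbf 1_{F_j}$ on $E_j'$.

Let $M$ be a large common multiple of the denominators of all the values of $\gamma_j$ on $E_j$, $1\le j\le\ell$. Put
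$$\sigma'(y):=G^{\lfloor\nu My\rfloor}\sigma(y),\qquad\gamma_j':=\gamma_j+\frac{\chi_j}{\nu M}.$$
This is a configuration. If $M$ is large enough, then $\|\gamma_j'-\gamma_j\|_{C^k}\le\delta$, and $\sigma(y+\gamma_j'(y))=\sigma(y+\gamma_j(y))$ on $E_j'$.

Let $y\in E_j'$ and $a:=\lfloor\nu My\rfloor$. Since $M\gamma_j(y)$ and $\chi_j(y)$ are integers,
$$\lfloor\nu M(y+\gamma_j'(y))\rfloor\equiv a+\chi_j(y)\pmod\nu.$$
Therefore $d_j'(y)=G^ad_j(y)G^{-\chi_j(y)}G^{-a}$, and
$$|d_j'(y)-I|=|d_j(y)-G^{\chi_j(y)}|.$$
This is at most $\varepsilon$ on $E_j'\cap F_j$ and equals $|d_j(y)-I|$ on $E_j'\setminus F_j$. The claim \eqref{step} follows.

Start from $\sigma=I$, $\gamma_j=0$ and $E_j=\T$. Apply the claim with $\delta=2^{-i-1}\varepsilon$ at step $i=1,2,\dots$, and stop when $b\le\varepsilon/2$. The resulting configuration proves the lemma.
\end{proof}

\begin{lem}\label{lem flow}
Let $B_1,\dots,B_\ell$ be skew-Hermitian $N\times N$ matrices, $k\ge2$ and $\varepsilon>0$. There are smooth real vector fields $Y_1,\dots,Y_\ell$ on $\T^2$ and smooth functions $\Phi_0,\dots,\Phi_\ell:\T^2\to\C^{N\times N}$, all of norm at most $1$ pointwise, such that for $1\le j\le\ell$
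$$\|Y_j\|_{C^k}+\|\Phi_0^*\Phi_0-I\|_k+\|\Phi_j-\Phi_0\|_k+\|Y_j\Phi_j-\Phi_jB_j\|_k\le\varepsilon.$$
\end{lem}

\begin{proof}
Fix a large integer $m$ and a smooth $\beta:[0,1]\to[0,1]$ which is $0$ on $[0,1-1/m]$ and $1$ near $1$. Put $U_j:=e^{B_j/m}$ and let $\delta\in(0,1/2)$. By Lemma \ref{lem circle} and mollification, there are $\gamma_j$ with $\|\gamma_j\|_{C^k}\le\delta$ and a smooth $\sigma$ with $|\sigma|\le1$ such that
$$\|\sigma^*\sigma-I\|_k\le\delta,\qquad\|e_j\|_k\le\delta,\quad\text{where }e_j(y):=\sigma(y+\gamma_j(y))U_j^{-1}-\sigma(y).$$

For $(z,y)\in\T^2$, let $\tau$ be the fractional part of $m^2z$, and define $y_0$ by
$$y=y_0+\beta(\tau)\gamma_j(y_0).$$
For each $\tau$, the map $y_0\mapsto y$ is a diffeomorphism of $\T$ with derivative in $[1/2,3/2]$. Set $\Phi_0:=\sigma(y)$ and
$$Y_j:=\frac1m\partial_z+m\beta'(\tau)\gamma_j(y_0)\partial_y,\qquad
\Phi_j:=\big[\sigma(y_0)+\beta(\tau)e_j(y_0)\big]e^{\tau B_j/m}.$$
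The bracket is a convex combination of two contractions, so $|\Phi_j|\le1$. Near $\tau=0$ we have $\Phi_j=\sigma(y)e^{\tau B_j/m}$, and near $\tau=1$ we have $\Phi_j=\sigma(y)e^{(\tau-1)B_j/m}$. In both places $Y_j=m^{-1}\partial_z$. Hence $\Phi_j$ and $Y_j$ are smooth on $\T^2$.

In the coordinates $(\tau,y_0)$ we have $Y_j=m\partial_\tau$, so
$$Y_j\Phi_j-\Phi_jB_j=m\beta'(\tau)e_j(y_0)e^{\tau B_j/m}.$$
Thus $\|Y_j\Phi_j-\Phi_jB_j\|_k\le C_{m,k}\delta$ and $\|Y_j\|_{C^k}\le1/m+C_{m,k}\delta$. Moreover, $|\Phi_j-\Phi_0|$ is at most $|B_j|/m$ where $\tau\le1-1/m$, and at most $2$ on the remaining set, which has measure $1/m$. It suffices to take first $m$ large and then $\delta$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro real}]
Let $\delta>0$. Choose $\chi,\widetilde\chi\in C_c^\infty(Q;[0,1])$ with $\|1-\chi\|_{k,Q}\le\delta$ and $\widetilde\chi=1$ on $\supp\chi$. Let $R\ge\|\nabla\chi\|_\infty/\delta$, and put
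$$E(x_1):=e^{Rx_1M_1},\qquad B(x_1):=E(x_1)M_2E(x_1)^{-1}.$$
Then $E$ is unitary and $B$ is skew-Hermitian. Divide the $x_1$-side of $Q$ into intervals $I_1,\dots,I_\ell$ such that $|B(x_1)-B_j|\le\delta$ on $I_j$, where $B_j$ is a value of $B$. Choose smooth $[0,1]$-valued functions $\zeta_j,\widetilde\zeta_j$ of $x_1$, supported in the interior of $I_j$, with $\|1-\sum_j\zeta_j\|_{k,Q}\le\delta$ and $\widetilde\zeta_j=1$ on $\supp\zeta_j$.

Only now apply Lemma \ref{lem flow}, to $RB_1,\dots,RB_\ell$ and with a small $\varepsilon'$. Regard $Y_j$ and $\Phi_j$ as periodic in the variables $(x_2,x_3)$. Define
$$\Phi:=\Phi_0+\sum_j\widetilde\zeta_j(\Phi_j-\Phi_0),\qquad\Psi:=\chi\Phi E,\qquad Y:=\widetilde\chi\sum_j\zeta_jY_j.$$
Then $|\Psi|\le1$ and $\Psi^*\Psi-I=E^*(\chi^2\Phi^*\Phi-I)E$. The field $Y$ annihilates functions of $x_1$, and $\Phi=\Phi_j$ where $\zeta_j\ne0$. Consequently,
\begin{align*}
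(R^{-1}\partial_1\Psi-\Psi M_1)E^{-1}&=R^{-1}(\partial_1\chi)\Phi+R^{-1}\chi\sum_j\widetilde\zeta_j{}'(\Phi_j-\Phi_0),\\
(R^{-1}Y\Psi-\Psi M_2)E^{-1}&=R^{-1}(Y\chi)\Phi+\chi\sum_j\zeta_j\big(R^{-1}Y_j\Phi_j-\Phi_jB\big)-\chi\Big(1-\sum_j\zeta_j\Big)\Phi B.
\end{align*}
Let $\varepsilon'\to0$, with all earlier choices fixed. Then $\|Y\|_{C^k}\to0$, and the three errors in the proposition have upper limits at most $2\delta$, $\delta$ and $(1+|M_2|)\delta$. Taking $\delta<\varepsilon/(4+|M_2|)$ completes the proof.
\end{proof}

\section{Proof of Proposition \ref{pro univ}}\label{s6}

Let $\kappa:=\tan\theta$, $a_{11}=a_{22}:=1$ and $a_{12}=-a_{21}:=\kappa$. We first write any matrix of angle $\theta$ in divergence form.

\begin{lem}\label{lem alg}
Let $T$ be an $N\times N$ matrix of angle $\theta$, and let $\iota\xi:=(0,\xi,0)\in\C^{3N}$. There are skew-Hermitian $3N\times3N$ matrices $M_1,M_2$, with $|M_i|^2\le2|T|$, such that
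\begin{equation}\label{alg}
\sum_{i,j}a_{ij}M_i^*M_j\iota=\iota T,\qquad\sum_{i,j}a_{ji}M_i^*M_j\iota=\iota T^*.
\end{equation}
In particular, $|M_1\iota\xi|^2+|M_2\iota\xi|^2=\Re\langle T\xi,\xi\rangle$.
\end{lem}

\begin{proof}
Write $T=H_1+iH_2$ with $H_1,H_2$ Hermitian. By \eqref{sector}, $0\le H_1\pm H_2/\kappa\le2H_1$. Let $Z_\pm$ be the square roots of these matrices, and put
$$Z(\xi_1,\xi_2,\xi_3):=(0,Z_+\xi_1,Z_-\xi_2),\qquad M_1:=\frac{Z-Z^*}2,\qquad M_2:=\frac{Z+Z^*}{2i}.$$
Since $M_1+iM_2=Z$ and $M_1-iM_2=-Z^*$,
$$M_1^*M_1+M_2^*M_2\pm\kappa(M_1^*M_2-M_2^*M_1)=\frac{1\mp i\kappa}2Z^*Z+\frac{1\pm i\kappa}2ZZ^*.$$
Now use $Z^*Z\iota=\iota Z_-^2$ and $ZZ^*\iota=\iota Z_+^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro univ}]
Choose matrices $T_k$, $k\ge2$, of angle $\theta$ and of varying sizes, such that every matrix of angle $\theta$ is the limit of a subsequence. Let $M_{1,k},M_{2,k}$ be given by Lemma \ref{lem alg}. Choose cubes $Q_k$ which tend to the origin and have disjoint closures in $\{0<|x|<1/2\}$.

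Proposition \ref{pro real}, applied on $Q_k$ with exponent $k$ and $\varepsilon=2^{-k}$, gives $R_k\ge k$, a field $Y^{(k)}$ and a function $\Psi_k$. The series $Y:=\sum_kY^{(k)}$ converges in every $C^m$, so $Y\in C_c^\infty(\R^n;\R^n)$.

Choose a smooth $\mu\ge0$ which is positive away from $0$, equals $1$ for $|x|\ge1$, and satisfies $\mu\sum_i|\partial_i\Psi_k|^2\le1$ for every $k$. Near the origin, a sum of rapidly decreasing multiples of bump functions on dyadic annuli will do, since each annulus meets only finitely many $Q_k$. Define $A$ by
$$A\xi\cdot\eta:=\xi_1\eta_1+(Y\cdot\xi)(Y\cdot\eta)+\kappa\big[(Y\cdot\xi)\eta_1-\xi_1(Y\cdot\eta)\big]+\mu\sum_{i\ge2}\xi_i\eta_i.$$
Then $A$ is admissible of angle $\theta$, $A=I$ for $|x|\ge1$, and $S$ is positive definite away from $0$. With $X_1:=\partial_1$ and $X_2:=Y$,
\begin{align*}
\mathfrak a(f,v)&=\sum_{i,j=1}^2a_{ij}\langle X_jf,X_iv\rangle+\sum_{i\ge2}\langle\mu\,\partial_if,\partial_iv\rangle+\langle f,v\rangle,\\
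|\nabla_Sf|^2&=|X_1f|^2+|X_2f|^2+\mu\sum_{i\ge2}|\partial_if|^2.
\end{align*}

Given $T$, pass to a subsequence along which $T_k\to T$. The matrices $M_{i,k}$ are then bounded. Put $\widehat\Psi_k:=|Q_k|^{-1/2}\Psi_k$ and $J_k\xi:=\widehat\Psi_k\iota\xi$. Assertion (i) is immediate. Assertion (ii) follows from Proposition \ref{pro real}, the choice of $\mu$ and Lemma \ref{lem alg}, because $\|\cdot\|_{p,Q_k}\le\|\cdot\|_{k,Q_k}$ for $k\ge p$.

We turn to (iii). The formal adjoint of $X_i$ is $X_i^*=-X_i-\dv X_i$, and $\dv X_i$ is bounded. Hence, with errors tending to zero in $L^2$,
$$R_k^{-1}X_j\widehat\Psi_k=\widehat\Psi_kM_{j,k}+o(1),\qquad R_k^{-1}X_i^*\widehat\Psi_k=\widehat\Psi_kM_{i,k}^*+o(1).$$
Use the first relation, integrate by parts, and use the second. For fixed $\eta$, and uniformly in $v\in C_c^\infty(\R^n;\C^{3N})$, this gives
$$R_k^{-2}\langle X_jJ_k\eta,X_iv\rangle=\langle\widehat\Psi_kM_{i,k}^*M_{j,k}\iota\eta,v\rangle+o(1)\big(\|v\|+R_k^{-1}\|v\|_V\big).$$
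The other terms of $\mathfrak a(J_k\eta,v)$ are $O(\|v\|_V)$. By \eqref{alg} and $T_k\to T$, we obtain
\begin{equation}\label{quasi}
R_k^{-2}\mathfrak a(J_k\eta,v)=\langle J_kT\eta,v\rangle+o(1)\big(\|v\|+R_k^{-1}\|v\|_V\big).
\end{equation}
By density this holds for all $v$ with components in $V$.

Let $\eta:=(I+t^2T)^{-1}\xi$ and $e_k:=(I+t^2R_k^{-2}L)^{-1}J_k\xi-J_k\eta$. Then
$$\langle e_k,v\rangle+t^2R_k^{-2}\mathfrak a(e_k,v)=t^2\big[\langle J_kT\eta,v\rangle-R_k^{-2}\mathfrak a(J_k\eta,v)\big].$$
Take $v=e_k$. By \eqref{quasi},
$$\|e_k\|^2+t^2R_k^{-2}\|e_k\|_V^2\le o(1)\big(\|e_k\|+R_k^{-1}\|e_k\|_V\big),$$
so $\|e_k\|\to0$. The second identity in \eqref{alg} gives the same conclusion for $L^*$ and $T^*$.
\end{proof}

\section{Proofs of Theorems \ref{thm plane} and \ref{thm space}}\label{s7}

We deduce Theorem \ref{thm plane} from Proposition \ref{pro dec}, and Theorem \ref{thm space} from Proposition \ref{pro univ}.

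\begin{proof}[Proof of Theorem \ref{thm plane}]
\emph{Step 1: local coordinates.} Let $\tau:=A_{11}+A_{22}$ and $\Omega:=\{\tau>0\}$. By \eqref{bound}, $|A|\lesssim\tau$, and by Lemma \ref{lem comm}(i), $\sqrt\tau$ is Lipschitz.

Fix $z_0\in\Omega$ and let $r:=\sqrt{\tau(z_0)}$. The substitution $z\mapsto z_0+rz$ replaces $A$ by $r^{-2}A(z_0+rz)$. It multiplies all $L^2$ norms by one factor, which cancels from the estimates below. In this step $A$ denotes the rescaled matrix.

On the unit disc, $A$ is bounded uniformly in $z_0$. Its derivatives of order at least two are uniformly bounded because $r\lesssim1$, and the first derivatives are bounded by interpolation. The trace of $A(0)$ is $1$, so after interchanging the coordinates if necessary, $A_{11}(0)\ge1/2$.

Hence there is $\delta>0$, independent of $z_0$, with the following properties on $\{|z|<5\delta\}$. First, $A_{11}\ge1/4$. Second, $x:=z_1$ and the solution $y$ of
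$$A_{11}\partial_1y+A_{12}\partial_2y=0,\qquad y(0,z_2)=z_2,$$
form a chart which, together with its inverse, has uniformly bounded derivatives. The equation for $y$ says that the upper right entry of the transformed matrix vanishes. Thus
$$\int A\nabla w\cdot\overline{\nabla v}\,dz=\iint\gamma\,M\nabla_{x,y}w\cdot\overline{\nabla_{x,y}v}\,dx\,dy,\qquad M=\begin{pmatrix}1&0\\s&q\end{pmatrix},$$
where $\gamma\sim1$, and $\gamma,s,q$ are uniformly bounded with their derivatives.

The matrix $M$ has angle $\theta$, so $q\ge0$. Apply \eqref{bound} to $Me_1\cdot e_2=s$, $M\xi\cdot e_1=\xi_1$ and $Me_2\cdot\xi=q\xi_2$. We get $|s|\le\Lambda\sqrt q$ and $M\xi\cdot\xi\sim\xi_1^2+q\xi_2^2$, that is,
\begin{equation}\label{equiv}
|\nabla_Sv|^2\sim|\partial_xv|^2+q|\partial_yv|^2.
\end{equation}

Replace $(s,q)$ by $(\chi s,\chi^2q)$, where $\chi$ is a cutoff supported in the chart and equal to $1$ for $|z|\le4\delta$. We are then in the setting of \eqref{model}. Where $|z|<4\delta$,
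$$\dv(\gamma M\nabla w)=\gamma Pw+\big[\partial_x\gamma+\partial_y(\gamma s)\big]\partial_xw+\partial_y(\gamma q)\,\partial_yw,$$
and $|\partial_y(\gamma q)|\lesssim\sqrt q$ by Lemma \ref{lem comm}(i). So, for $w\in H^2$ and $v$ supported in $\{|z|<4\delta\}$,
\begin{equation}\label{chart}
\int(Lw)\overline v\,dz=-\iint(Pw)\,\gamma\overline v\,dx\,dy+O(\|w\|_*\|v\|),
\end{equation}
where $L$ is read as a differential expression.

\emph{Step 2: gluing.} We return to the original variables. We may assume that $\rho:=\delta\sqrt\tau$ has Lipschitz constant at most $1/20$. The Whitney construction gives discs $B_\nu:=B(z_\nu,\rho(z_\nu))$ which cover $\Omega$, such that the discs $4B_\nu\subset\Omega$ have bounded overlap and are locally finite in $\Omega$.

Take a partition of unity $0\le\phi_\nu\in C_c^\infty(2B_\nu)$ on $\Omega$, and $\psi_\nu\in C_c^\infty(3B_\nu)$ equal to $1$ on $2B_\nu$, all with derivatives of order $i$ of size $O(\rho(z_\nu)^{-i})$. By Step 1, $|A|\lesssim\rho(z_\nu)^2$ and $|\nabla A|\lesssim\rho(z_\nu)$ on $4B_\nu$. Hence
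\begin{equation}\label{cut}
|\nabla_S\phi_\nu|+|\nabla_S\psi_\nu|+|\dv(A\nabla\psi_\nu)|\lesssim1.
\end{equation}

Let $u\in C_c^\infty(\R^2)$. Apply Proposition \ref{pro dec} to $\phi_\nu u$ in the chart at $z_\nu$, pull the pieces back, and multiply them by $\psi_\nu$. We obtain $\phi_\nu u=\sum_ju_{\nu,j}$, where $u_{\nu,j}\in H^2$ is supported in $3B_\nu$ and so belongs to $D(L)$. Note that
$$L(\psi_\nu w)=\psi_\nu Lw-2S\nabla\psi_\nu\cdot\nabla w-w\dv(A\nabla\psi_\nu).$$
Combine this with \eqref{equiv}, \eqref{chart}, \eqref{cut}, and \eqref{gain} for the test function $\gamma\psi_\nu v$. We find numbers $c_{\nu,j}$ with $\sum_jc_{\nu,j}^2\lesssim\|\phi_\nu u\|_V^2$ and $\|u_{\nu,j}\|\le2^{-j}c_{\nu,j}$, such that
$$t|\langle Lu_{\nu,j},v\rangle|\le c_{\nu,j}(2^jt)^{1/2}\big(\|v\|_{L^2(3B_\nu)}+t\|\nabla_Sv\|_{L^2(3B_\nu)}\big)$$
for $t\le2^{-j}$ and $v\in C_c^\infty$. The lower order terms were absorbed by using $t\le(2^jt)^{1/2}$. By density the estimate holds for $v\in V$.

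Let $F$ be a finite set of indices, and put
$$u^F:=\sum_{\nu\in F}\phi_\nu u,\qquad u_j:=\sum_{\nu\in F}u_{\nu,j},\qquad c_j^2:=\sum_{\nu\in F}c_{\nu,j}^2.$$
By bounded overlap and \eqref{cut}, $\sum_jc_j^2\lesssim\|u\|_V^2$, $\|u_j\|\lesssim2^{-j}c_j$ and
\begin{equation}\label{global}
t|\langle Lu_j,v\rangle|\lesssim c_j(2^jt)^{1/2}\big(\|v\|+t\|v\|_V\big),\qquad t\le2^{-j}.
\end{equation}

\emph{Step 3: the $L^2$ estimate.} For $t\le2^{-j}$, take $v=(I+t^2L^*)^{-1}g$ in \eqref{global} and use \eqref{res}. For $t>2^{-j}$, use $\|\Theta_t\|\le2/t$. Together these give
$$\|\Theta_tu_j\|\lesssim c_j\min\{(2^jt)^{1/2},(2^jt)^{-1}\}.$$
Since $u^F=\sum_ju_j$, Schur's test and \eqref{quad} yield $\|L^{1/2}u^F\|\lesssim\|u\|_V$, uniformly in $F$.

Let $F$ increase to the set of all indices. We have $|\nabla_Su^F|\lesssim|u|+|\nabla_Su|$, and $S=0$ outside $\Omega$. By dominated convergence, $u^F\to u\mathbf 1_\Omega$ and $\nabla_Su^F\to\nabla_Su$ in $L^2$. By \eqref{quad} and Fatou's lemma, $\|L^{1/2}(u\mathbf 1_\Omega)\|\lesssim\|u\|_V$.

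The remainder $u^\circ:=u-u\mathbf 1_\Omega$ lies in $V$ and has $\nabla_Su^\circ=0$. Thus $Lu^\circ=u^\circ$ and $L^{1/2}u^\circ=u^\circ$. This proves (RR$_2$) for $L$. The same argument applies to $A^{\rm T}$, and Lemma \ref{lem dual}(ii) gives the first assertion of the theorem.

\emph{Step 4: the $L^p$ estimates.} We follow the obstacle argument of \cite{CJLL26}, which adapts an idea of Ouyang, Spector and Stockdale. See \cite{Ou26} for nonsymmetric uniformly elliptic operators.

Let $f$, $\alpha$ and $g$ be as in Lemma \ref{lem obs}. By Step 3, $u:=L^{-1/2}(f-g)\in V$. Moreover, $|\{u\ne0\}|\le\|f\|_1/\alpha$ and $\|g\|^2\le\alpha\|f\|_1$. By \eqref{local}, $\nabla_SL^{-1/2}f=\nabla_SL^{-1/2}g$ almost everywhere on $\{u=0\}$. Therefore
$$\big|\{|\nabla_SL^{-1/2}f|>\alpha\}\big|\le|\{u\ne0\}|+\alpha^{-2}\|\nabla_SL^{-1/2}g\|^2\lesssim\frac{\|f\|_1}\alpha.$$
Marcinkiewicz interpolation and the contractivity of $L^{-1/2}$ on $L^p$ give (R$_p$) for $p\in(1,2]$. The same holds for $L^*$, so Lemma \ref{lem dual}(i) gives (RR$_p$) for $p\in[2,\infty)$.
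\end{proof}

\begin{proof}[Proof of Theorem \ref{thm space}]
Take $A$ from Proposition \ref{pro univ}. Let $T$ have angle $\theta$, take the corresponding $R_k$, $Q_k$ and $J_k$, and put $L_k:=R_k^{-2}L$. We first show that
\begin{equation}\label{limit}
\langle L_k^{1/2}J_k\xi,J_k\eta\rangle\to\langle T^{1/2}\xi,\eta\rangle.
\end{equation}
By \eqref{formula}, the left side equals $\frac2\pi\int_0^\infty G_k(t)\,dt$, where
$$G_k(t):=t^{-2}\big\langle J_k\xi-(I+t^2L_k)^{-1}J_k\xi,J_k\eta\big\rangle=R_k^{-2}\mathfrak a\big((I+t^2L_k)^{-1}J_k\xi,J_k\eta\big).$$
The first expression is $O(t^{-2})$, and by Proposition \ref{pro univ}(i) and (iii) it tends to $\langle T(I+t^2T)^{-1}\xi,\eta\rangle$. The second is bounded uniformly in $k$ and $t$, by \eqref{res} and Proposition \ref{pro univ}(i) and (ii) with $p=2$. Dominated convergence proves \eqref{limit}.

Suppose that (RR$_p$) holds for some $p\in(1,\infty)$. Apply it to $\sum_i\pm f_i$ and average the $p$th powers over the signs. By Khintchine's inequality, it extends to vector-valued functions with a constant $C$ independent of the number of components. Since $\|J_k\eta\|_{p'}\le|Q_k|^{\frac12-\frac1p}|\eta|$, we obtain
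$$|\langle L_k^{1/2}J_k\xi,J_k\eta\rangle|\le C|Q_k|^{\frac12-\frac1p}R_k^{-1}\big(\|J_k\xi\|_p+\|\nabla_SJ_k\xi\|_p\big)|\eta|.$$
Let $k\to\infty$. By \eqref{limit} and Proposition \ref{pro univ}(i) and (ii),
$$|T^{1/2}\xi|\le C(\Re\langle T\xi,\xi\rangle)^{1/2}$$
for every matrix $T$ of angle $\theta$ and every $\xi$. This contradicts Lemma \ref{lem mc}.

So (RR$_p$) fails for $L$, for every $p\in(1,\infty)$. It fails for $L^*$ by the same argument, since $T^*$ also ranges over all matrices of angle $\theta$. By Lemma \ref{lem dual}(i), (R$_p$) then fails for $L$, for every $p\in(1,\infty)$. This proves (i).

By the closed graph theorem, $V\subset D(L^{1/2})$ would imply (RR$_2$), and $D(L^{1/2})\subset V$ would imply (R$_2$). If $D(L^{1/2})=D((L^*)^{1/2})$, the two graph norms would be equivalent, and \eqref{coer} would again give (R$_2$). Thus (ii) follows from (i).
\end{proof}

\end{document}
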